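\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\CC}{\mathbb{C}_\infty}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{T}}
\newcommand{\TT}{\mathrm{T}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\LA}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\adj}{\mathrm{adj}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
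\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\begin{frontmatter}

\title{Multiplicity one for Drinfeld modular forms in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every even $q$ and every weight, we determine the space of Drinfeld cusp forms for $\GL_2(\Fq[T])$ as a Hecke module. It is free of rank one over the Hecke algebra, and this algebra is a product of local rings $\CC[\eps_1,\dots,\eps_m]/(\eps_1^2,\dots,\eps_m^2)$ indexed by explicit binary forests. All eigenforms are constructed from determinants attached to the inseparable extension $\Fq(\sqrt T)$. For even $q$ we obtain: (i)~a positive answer to Gekeler's question of whether an eigenform is determined by its weight and its eigenvalues; (ii)~a list of all eigensystems, with their multiplicities and $T$-adic slopes; (iii)~the diagonalizability of the square of every Hecke operator; (iv)~the non-smoothness of the Hecke algebra in every large weight.
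\end{abstract}

\end{frontmatter}

\section{Introduction}

A classical cuspidal eigenform of level one is determined up to a scalar by its Hecke eigenvalues, because these are its normalized Fourier coefficients. For the Drinfeld modular forms of Goss \cite{Go} and Gekeler \cite{Gek} this argument is not available, and its conclusion is false: forms of different weights can have the same eigenvalues. Gekeler's question, recorded in \cite[Sec.~2]{Pet}, is whether the eigenvalues \emph{together with the weight} determine an eigenform for $\GL_2(\Fq[T])$. Armana \cite[Thm.~7.7]{Arm} obtained positive results in low weight, and Petrov \cite{Pet} proved uniqueness among the cusp forms that have an $A$-expansion.

In characteristic two the question cannot be settled by separating eigenvalues. De Vries \cite{dV1} showed that each Hecke operator then has repeated eigenvalues in all but finitely many weights. He also found the eigenvalues of odd multiplicity; the others are invisible to traces (see also \cite{dV2}). Non-diagonalizable operators are known at level $T$ \cite{LM,BV}, and Joshi and Petrov \cite{JP} raised the possibility that the Hecke algebra of level one is not smooth in large weight. In this paper we answer Gekeler's question for all even $q$ by computing the whole Hecke module. We do not treat odd $q$.

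Throughout, $q=2^e$, $A=\Fq[T]$ and $K=\Fq(T)$. We write $K_\infty=\Fq((1/T))$, and $\CC$ is the completion of an algebraic closure of $K_\infty$. The letter $\wp$ denotes a monic prime of $A$. As $q-1$ is odd, $\GL_2(A)=\Fq^\times\times\Gamma$ with $\Gamma=\SL_2(A)$, and the weight of a non-zero form determines its type. So we write $M_k\supset S_k$ for the modular forms and the cusp forms of weight $k$, for either group. The Hecke operators are normalized as in \cite{Gek,Pet}:
\[
\TT_\wp f(z)=\wp^kf(\wp z)+\sum_{\deg\beta<\deg\wp}f\Big(\frac{z+\beta}{\wp}\Big).
\]
Let $\HH_k$ be the $\CC$-algebra that they generate on $S_k$. The \emph{bits} of an integer are the powers of $2$ in its binary expansion.

\begin{definition}\label{forest}
Let $\nu\ge0$. For $\sigma\in\ZZ/e\ZZ$, let $Z_\sigma(\nu)$ be the set of bits $2^i$ of $\nu$ with $i\equiv\sigma$. Start from $Z_\sigma=Z_\sigma(\nu)$, and repeat the following step as long as some $Z_\sigma$ has at least two elements. Choose $\sigma$ so that the second smallest element $b$ of $Z_\sigma$ is least, and let $a$ be the smallest element of $Z_\sigma$. Remove $a$ and $b$, and do one of two things:
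\begin{itemize}
\item \emph{carry} the sum $a+b$, that is, insert it into $Z_{\sigma+1}$;
\item \emph{record} the sum $a+b$, and insert it nowhere.
\end{itemize}
A \emph{forest on $\nu$} is a run of this procedure that ends with exactly one element in every $Z_\sigma$. We write $R_\sigma$ for the set of sums recorded in steps at $\sigma$, and $m(F)=\sum_\sigma|R_\sigma|$ for a forest $F$. Put
\[
J_k=\Big\{j\in\ZZ:\ 0\le 2j\le k-2,\ \tbinom{k-2-j}{j}\text{ is odd}\Big\}.
\]
A \emph{forest of weight $k$} consists of some $j\in J_k$ and a forest on $k-2-2j$.
\end{definition}

Let $\FF$ be an algebraic closure of $\Fq$. Embed $K$ in $E=\FF((\vt))$ by $T\mapsto\vt^2$, and extend this to an embedding of the algebraic closure of $K$ in $\CC$ into $\overline E$. For $a=\sum a_iT^i\in A$, write $a^{[\sigma]}(w)=\sum a_i^{2^\sigma}w^i$.

\begin{theorem}\label{main}
Let $q$ be even and $k\ge2$. Then $S_k$ is a free $\HH_k$-module of rank one, and
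\[
\HH_k\cong\prod_F\CC[\eps_1,\dots,\eps_{m(F)}]/(\eps_1^2,\dots,\eps_{m(F)}^2),
\]
where $F$ runs over the forests of weight $k$. The eigensystem belonging to $F$ is
\begin{equation}\label{eigsys}
\la_F(\wp)=\wp^{j+1}\prod_{\sigma}\prod_{u\in R_\sigma}\wp^{[\sigma]}(w_u),
\end{equation}
where the elements $w_u\in\vt^u(1+\vt\FF_2[[\vt]])$ depend on $F$ but not on $\wp$.
\end{theorem}

The $w_u$ come from the explicit equations \eqref{bethe} below. The proof of Theorem~\ref{main} is in Section~\ref{proof}. In Section~\ref{conseq} we deduce, for all even $q$:
\begin{itemize}
\item multiplicity one in every weight (Theorem~\ref{multone});
\item that the eigensystems $\{\wp^n\}$ are the only ones whose generalized eigenspace is a line (Theorem~\ref{power});
\item that every $\TT_\wp^2$ is diagonalizable, while the eigenforms span only a vanishing proportion of $S_k$ as $k$ grows (Theorem~\ref{nondiag}).
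\end{itemize}

\begin{rmk}
We use Teitelbaum's description of cusp forms by harmonic cocycles \cite{Tei}. The reduction to irreducible coefficients follows B\"ockle, Gr\"af and Perkins \cite{BGP}. The shape of \eqref{eigsys} agrees with B\"ockle's theorem that eigensystems come from Hecke characters \cite{Boe2}. Our main tool is a harmonic cocycle made of Pl\"ucker vectors. It is modeled on the determinantal construction of generalized theta functions (see \cite{BL}). The equations \eqref{bethe} and the freeness statement were suggested by the Bethe ansatz for the Gaudin model \cite{MTV} and by its relation to Hecke operators \cite{EFK}. No result of these last three papers is used.
\end{rmk}

\section{Properties of Forests and of Harmonic Cocycles}

Fix a forest on $\nu$. Let $C_\sigma$ be the set of sums carried in steps at $\sigma$. Then $U_\sigma=Z_\sigma(\nu)\cup C_{\sigma-1}$ is the set of integers that lie in $Z_\sigma$ at some stage. Put $C=\bigcup C_\sigma$ and $R=\bigcup R_\sigma$.

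\begin{lemma}\label{comb}
\begin{enumerate}
\item[(a)] The sums formed in the steps are distinct, and none is a power of $2$. No two elements of $R$ share a bit.
\item[(b)] If $U_\sigma=\{u_1<\dots<u_n\}$, then $n$ is odd, and the steps at $\sigma$ remove the pairs $(u_1,u_2),\dots,(u_{n-2},u_{n-1})$.
\item[(c)] The forest is determined by $\nu$ and $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
At each stage, the current elements and the sums already recorded partition the bits of $\nu$. A step merges two parts, and a recorded part is never merged again. This gives (a).

After a step that removes $a<b$ from $Z_\sigma$, every set with at least two elements has second smallest element greater than $b$. So $b$ increases from step to step, and every number inserted from then on exceeds $b$. Hence all later members of $Z_\sigma$ exceed $b$, which gives (b).

For (c), consider the first step at which two runs differ. One records $a+b$. The other carries it, and by (a) never records it.
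\end{proof}

\begin{lemma}\label{separate}
Consider systems of the form \eqref{eigsys}, with any $j\ge0$, any forest, and any $w_u\in E$ of valuation $u$. Such a system determines $j$ and $R$.
\end{lemma}

\begin{proof}
Extend the system multiplicatively to monic polynomials, evaluate it at $1+T^n$, and divide by $1+T^n$. The result is $\prod_{w\in Y}(1+w^n)$, where $Y$ consists of the $w_u$ and of the $T^b$ for the bits $b$ of $j$. By Lemma~\ref{comb}(a), the valuations $u$ and $2b$ are distinct, and they determine $j$ and $R$. So it suffices to recover $Y$.

If $w\in Y$ has least valuation, the product is $1+w^n(1+o(1))$ as $n\to\infty$. If a second such set $Y'$ gives the same products, then it is non-empty, and its element $w'$ of least valuation satisfies $(w/w')^n\to1$. Hence $w=w'$. Cancel this factor and use induction.
\end{proof}

We turn to cocycles on the Bruhat--Tits tree of $\mathrm{PGL}_2(K_\infty)$. In characteristic two, orientations can be ignored. A function on the edges is \emph{harmonic} if its sum over the $q+1$ edges at each vertex is zero. Let $V$ be a finite-dimensional representation of $\GL_2(K)$ over $K$. Let $\cC(V)$ be the space of $K$-valued functions $c(\ee,v)$ that are harmonic in the edge $\ee$, linear in $v\in V$, and satisfy $c(\gamma\ee,\gamma v)=c(\ee,v)$ for $\gamma\in\Gamma$. Put
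\[
(\bT_\wp c)(\ee,v)=\sum_{\delta\in\Gamma\backslash\Delta_\wp}c(\delta\ee,\delta v),
\]
where $\Delta_\wp$ is the set of $2\times2$ matrices over $A$ of determinant $\wp$. Twisting $V$ by $\det^j$ leaves $\cC(V)$ unchanged and multiplies $\bT_\wp$ by $\wp^j$.

Write $g^{\adj}=\det(g)g^{-1}$. Let $\Sym^n$ be the space of homogeneous polynomials $Q$ of degree $n$ on column vectors, with $gQ=Q\circ g^{\adj}$.

\begin{theorem}[Teitelbaum \cite{Tei}; see also \cite{Boe1,BGP}]\label{residue}
For $k\ge2$, the residues $c_f(\ee,Q)=\mathrm{Res}_\ee\,Q(z,1)f(z)\,dz$ define an isomorphism $S_k\cong\cC(\Sym^{k-2})\otimes_K\CC$.
\end{theorem}

Under this isomorphism $\TT_\wp$ becomes $\wp\bT_\wp$. Indeed, put $(f|g)(z)=(g_{21}z+g_{22})^{-k}f(gz)$. A change of variable gives $c_f(g\ee,gQ)=\det(g)^{k-1}c_{f|g}(\ee,Q)$, and $\TT_\wp f=\wp^k\sum_\delta f|\delta$.

For a power $u$ of $2$, let $L_u$ be the space of linear forms $\ell$ in two variables, with $g$ acting by $\ell\mapsto\ell\circ(g^{\adj})^{(u)}$. Here $(u)$ raises the matrix entries to the power $u$. In general let $L_\nu=\bigotimes_uL_u$, where $u$ runs over the bits of $\nu$.

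\begin{lemma}\label{dimension}
The space $\cC(\Sym^{k-2})$ has a Hecke-stable filtration whose quotients are the spaces $\cC(\det^j\otimes L_{k-2-2j})$, one for each $j\in J_k$. Moreover,
\[
\dim\cC(L_\nu)=\sum_{F\text{ a forest on }\nu}2^{m(F)}.
\]
\end{lemma}

\begin{proof}
A fundamental domain for $\Gamma$ is a half-line with vertices $v_0,v_1,\dots$ and edges $\ee_i=v_iv_{i+1}$ \cite[II.1.6]{Ser}. For $i\ge1$, the stabilizer of $v_i$ fixes $\ee_i$ and permutes the other edges at $v_i$ transitively. Harmonicity at $v_i$ therefore just defines $c(\ee_i,\cdot)$ as a trace of $c(\ee_{i-1},\cdot)$. The stabilizer of $v_0$ is $\SL_2(\Fq)$, and that of $\ee_0$ is a Borel subgroup of it. So $\cC(V)$ is the space of Borel-invariant vectors in $V^*$ whose trace to $\SL_2(\Fq)$ vanishes. In other words,
\begin{equation}\label{steinberg}
\cC(V)\cong\Hom_{\SL_2(\Fq)}(\St,V^*),
\end{equation}
where $\St$ is the Steinberg module. The simple modules of $\SL_2(\Fq)$ are the $L_\nu$ with $0\le\nu<q$, and $\St=L_{q-1}$ is projective and self-dual \cite{Hum}. Hence $\cC$ is exact, and $\dim\cC(V)$ is the multiplicity of $\St$ as a composition factor of $V$.

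Sorting monomials by the parity of their exponents gives $\Sym^{2a+1}\cong L_1\otimes(\Sym^a)^{(2)}$ and
\[
0\to(\Sym^a)^{(2)}\to\Sym^{2a}\to\det\otimes(\Sym^{a-1})^{(2)}\to0.
\]
By induction, $\Sym^n$ has one subquotient $\det^j\otimes L_{n-2j}$ for each expansion $n=\sum n_i2^i$ with $n_i\in\{0,1,2\}$, where $j=\sum_{n_i=2}2^i$. These $j$ are the ones that share no bit with $n-2j$. By Lucas' theorem they form $J_{n+2}$.

Finally, at any stage of the procedure in Definition~\ref{forest}, consider the $\SL_2(\Fq)$-module $\bigotimes_\sigma L_{2^\sigma}^{\otimes|Z_\sigma|}$. At the start it is $L_\nu$. The module $L_{2^\sigma}\otimes L_{2^\sigma}$ has composition factors $L_{2^{\sigma+1}}$, once, and the trivial module, twice. These correspond to carrying and to recording. At the end of a run the module is simple, and it is $\St$ exactly when the run is a forest.
\end{proof}

The argument for \eqref{steinberg} also shows that the cocycles with values in a $K$-algebra $B$ form the module $\cC(V)\otimes_KB$.

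\section{Consequences of Theorem \ref{main}}\label{conseq}

\subsection{Gekeler's Question}

\begin{theorem}[Multiplicity one]\label{multone}
Let $q$ be even. Two eigenforms in $M_k$ with the same eigensystem are proportional.
\end{theorem}

\begin{proof}
For $k\le1$ we have $\dim M_k\le1$, so let $k\ge2$. In the ring $\CC[\eps_1,\dots,\eps_m]/(\eps_i^2)$, the annihilator of the maximal ideal is the line spanned by $\eps_1\cdots\eps_m$. This proves the claim for $S_k$. If $M_k\ne S_k$, a complement is spanned by the Eisenstein series, with eigensystem $\{\wp^k\}$ \cite[Sec.~7]{Gek}. Since $k-1\notin J_k$, Lemma~\ref{separate} shows that this system does not occur in $S_k$.
\end{proof}

\subsection{Power Eigensystems and $A$-expansions}

\begin{theorem}\label{power}
For $j\ge0$, the system $\{\wp^{j+1}\}$ occurs in $S_k$ if and only if $j\in J_k$ and $k-2-2j$ is a positive multiple of $q-1$. Its generalized eigenspace is then a line. For every other eigensystem in $S_k$, the generalized eigenspace has dimension $2^m$ with $m\ge1$.
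\end{theorem}

\begin{proof}
By Lemma~\ref{separate}, the power systems belong to the forests with $m(F)=0$. The sum $\sum_\sigma|Z_\sigma|2^\sigma$ is congruent to $\nu$ modulo $q-1$ at the start, and carrying preserves its class. If $\nu>0$, the run that always carries ends with at most one element in each set, and with at least one element in all. So it is a forest exactly when $q-1$ divides $\nu$. There is no forest on $0$.
\end{proof}

This agrees with de Vries' list of the eigenvalues of odd multiplicity \cite{dV1}. It also applies to Petrov's forms with $A$-expansions $f_{k,n}\in S_k$, which have eigensystem $\{\wp^n\}$ \cite{Pet}. For even $q$, each of them spans its generalized eigenspace in the whole of $S_k$.

\subsection{Diagonalizability}

\begin{theorem}\label{nondiag}
The operators $\TT_\wp^2$ are simultaneously diagonalizable on $S_k$. The eigenforms in $S_k$ span a space of dimension $O(k^{0.91})$. In particular, $\HH_k$ is not reduced, and so not smooth, for every sufficiently large $k$.
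\end{theorem}

\begin{proof}
The square of any element of $\CC[\eps_1,\dots,\eps_m]/(\eps_i^2)$ is a scalar. This gives the first claim.

By Theorem~\ref{multone}, the second claim is a bound for the number of forests. Let $2^\gamma$ be the golden ratio. A step lowers the number of elements by one or by two, so an integer with $s$ bits has at most $2^{\gamma s}$ runs. The number $b(n)=|J_{n+2}|$ satisfies $b(2a+1)=b(a)$ and $b(2a)=b(a)+b(a-1)$. One of $a$, $a-1$ is odd, so $\max_{n<2^r}b(n)$ grows at most like the Fibonacci numbers. Hence $|J_k|=O(k^\gamma)$. Let $s_j$ be the number of bits of $k-2-2j$. Then $\sum_{j\in J_k}2^{s_j}=\dim\Sym^{k-2}=k-1$, and H\"older's inequality gives
\[
\sum_{j\in J_k}2^{\gamma s_j}\le(k-1)^\gamma|J_k|^{1-\gamma}=O(k^{2\gamma-\gamma^2}),\qquad 2\gamma-\gamma^2<0.91.
\]
The last claim follows because $\dim S_k=k/(q^2-1)+O(1)$.
\end{proof}

\subsection{Slopes and Examples}

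The following is read off from \eqref{eigsys}.

\begin{coro}
All eigenvalues of all $\TT_\wp$ on $S_k$ lie in $\Fq[[\sqrt T]]$. The $T$-adic slopes of $\TT_T$ are the numbers $1+j+\frac12\sum_{u\in R}u$, where each forest $F$ of weight $k$ is counted $2^{m(F)}$ times.
\end{coro}

\begin{example}
Let $q=2$ and $k=9$. Then $J_9=\{0\}$, and we start from $\{1,2,4\}$. Carrying twice gives Petrov's form $f_{9,1}$. The only other forest records $3$, and \eqref{bethe} gives $w_3=\vt^3+\vt^5+\vt^6$. So $\TT_T$ has characteristic polynomial
\[
(Y+T)(Y^2+T^5+T^7+T^8),
\]
and the three-dimensional space $S_9$ contains two eigenforms up to scalars.
\end{example}

\begin{example}
Let $q=4$ and $k=25$. Then $J_{25}=\{0,8\}$. The only forest has $j=0$. It starts from $Z_0=\{1,4,16\}$ and $Z_1=\{2\}$, and records $5$. The two-dimensional space $S_{25}$ therefore has a single eigenform up to scalars, with $\la(T)^2=T^7+T^{19}+T^{22}$.
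\end{example}

\section{The Proof of Theorem \ref{main}}\label{proof}

For each forest $F$ we construct a free Hecke submodule of dimension $2^{m(F)}$. By Lemma~\ref{dimension}, these submodules will fill the whole space.

The field $K$ plays two roles. As a field of coefficients it lies in $E$, with $T=\vt^2$. As the field of matrix entries we embed it in $\Fq(X)$, with $T=X^2$. A superscript $\sigma$ on an object defined over $\Fq(X)$ means that its coefficients are raised to the power $2^\sigma$, while $X$ is fixed. A prime denotes $d/dX$.

We use two elementary facts. First, $\prod_\sigma\kappa^{2^\sigma}=1$ for $\kappa\in\Fq^\times$. Second, let $r$ be a power of $2$, and let $a,b\ge0$ with $a+b$ a positive multiple of $r-1$. Then
\begin{equation}\label{powersum}
\sum_{(s_1:s_2)\in\PP^1(\FF_r)}s_1^as_2^b=
\begin{cases}1&\text{if $a$ and $b$ are positive multiples of $r-1$,}\\0&\text{otherwise.}\end{cases}
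\end{equation}
Indeed, $r-1$ is odd, so the sum may be taken over all of $\FF_r^2$.

\subsection{A Cocycle of Pl\"ucker Vectors}

Let $\cO=\Fq[[1/X]]$. For an $\cO$-lattice $\LA\subset\Fq((1/X))^2$, put $H(\LA)=\LA\cap\Fq[X]^2$. Vector bundles on $\PP^1$ split. So there are a basis $b_1,b_2$ of $\Fq[X]^2$ of determinant $1$ and integers $n_1,n_2$ with
\begin{equation}\label{split}
\LA=\cO X^{n_1-1}b_1\oplus\cO X^{n_2-1}b_2.
\end{equation}
The vectors $X^ib_1$ for $0\le i<n_1$ and $X^ib_2$ for $0\le i<n_2$ form a basis of $H(\LA)$. The integer $\chi(\LA)=n_1+n_2$ depends only on the volume of $\LA$, and $\dim H(\LA)\ge\chi(\LA)$.

Suppose that $\chi(\LA)\ge0$. Let $h(\LA)\in\bigwedge_{\Fq}^{\chi(\LA)}\Fq[X]^2$ be the wedge of a basis of $H(\LA)$ if $\dim H(\LA)=\chi(\LA)$, and $0$ otherwise. It is defined up to $\Fq^\times$. By linear algebra we have the following rule.
\begin{itemize}
\item[$(*)$] Let $\eta$ be the wedge of $s$ linear forms on $H(\LA)$. The contraction of $h(\LA)$ with $\eta$ is the wedge of a basis of their common kernel if that kernel has dimension $\chi(\LA)-s$, and is $0$ otherwise.
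\end{itemize}

Fix an odd integer $N\ge1$. A vertex of the tree is represented by a lattice in $K_\infty^2$. Its $\cO$-span has even $\chi$, so it is homothetic to a unique lattice $L$ with $\chi(L)=N+1$. The edges $\ee$ at this vertex correspond to the lines in $L/X^{-1}L$, hence to the lattices $\LA_\ee$ strictly between $X^{-1}L$ and $L$. We have $\chi(\LA_\ee)=N$.

Both ends of $\ee$ give the same lattice $\LA_\ee$. Indeed, in a suitable basis their $\cO$-spans are $\cO\oplus\cO$ and $\cO\oplus X^{-2}\cO$, and each gives the homothety class of $\cO\oplus X^{-1}\cO$. For $g\in\GL_2(K)$ put
\[
\tilde g=g/\sqrt{\det g}\in\SL_2(\Fq(X)).
\]
Then $\LA_{g\ee}=\tilde g\LA_\ee$. Define
\[
\Theta(\ee)=\bigotimes_\sigma h(\LA_\ee)^\sigma\ \in\ \mathcal Y=\bigotimes_{\sigma\in\ZZ/e\ZZ}\ \bigwedge\nolimits_\FF^N\FF(X)^2.
\]
This does not depend on the basis used for $h(\LA_\ee)$. We let $g\in\GL_2(K)$ act on the factor of $\mathcal Y$ indexed by $\sigma$ through $\tilde g^\sigma$.

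\begin{lemma}\label{harmonic}
The function $\Theta$ is harmonic, and $\Theta(\gamma\ee)=\gamma\Theta(\ee)$ for $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
The second claim holds because $H(\gamma\LA)=\gamma H(\LA)$. For the first, choose coordinates $\mu_1,\mu_2$ on $L/X^{-1}L$. The edges at the vertex are cut out by the forms $s_1\mu_1+s_2\mu_2$, with $s\in\PP^1(\Fq)$. By $(*)$ we may take $h(\LA_\ee)=s_1y_1+s_2y_2$, with $y_1,y_2$ independent of $s$. So $\Theta(\ee)$ is a homogeneous polynomial of degree $q-1$ in $s$, and its sum is zero by \eqref{powersum}.
\end{proof}

\subsection{The Hecke Action}

Let $B$ be a commutative $E$-algebra. Call $x\in B$ \emph{generic} if $x-\alpha$ is a unit for every $\alpha\in\FF$. Then every non-zero element of $\FF[X]$ is invertible modulo $X-x$ and modulo $X^2-x$. For a linear form $\ell$ on $B^2$ and a generic $x$, we define two $B$-valued alternating forms on $\FF(X)^2$, called \emph{blocks}:
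\begin{itemize}
\item the $1$-form $\ell[x]\colon v\mapsto\ell(v(x))$, with \emph{polynomial} $X-x$;
\item the $2$-form $\ell\langle x\rangle=\ell_0\wedge\ell_1$, where $\ell(v)\equiv\ell_0(v)+\ell_1(v)X \bmod (X^2-x)$, with \emph{polynomial} $X^2-x$.
\end{itemize}
Let $\omega$ be a wedge of blocks. Its \emph{polynomial} $D\in B[X]$ is the product of the polynomials of the blocks. If $f=\prod_i(X-\alpha_i)$ multiplies each vector in a wedge $y$, then
\begin{equation}\label{scale}
\omega(f\cdot y)=\prod_iD(\alpha_i)\cdot\omega(y).
\end{equation}
To see this, take the determinant of $f$ on $B[X]/(X-x)$ and on $B[X]/(X^2-x)$.

Let $\ell^+,\ell^-$ be the two coordinate forms. On polynomial vectors, $\ell[\alpha]$ makes sense for any $\alpha$, including an indeterminate. Put $\pi[\alpha]=\ell^+[\alpha]\wedge\ell^-[\alpha]$. We have
\begin{equation}\label{cross}
(a\ell^++b\ell^-)\langle x\rangle=a^2\,\ell^+\langle x\rangle+ab\,\mu\langle x\rangle+b^2\,\ell^-\langle x\rangle,
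\end{equation}
where $\mu\langle x\rangle=\ell^+_0\wedge\ell^-_1+\ell^+_1\wedge\ell^-_0$. If $\xi^2=x$, then at $\alpha=\xi$ we have $\ell[\alpha]=\ell_0+\xi\ell_1$ and $\partial_\alpha\ell[\alpha]=\ell_1$. Hence
\begin{equation}\label{derivative}
\ell\langle x\rangle=\ell[\alpha]\wedge\partial_\alpha\ell[\alpha]\big|_{\alpha=\xi},\qquad
\mu\langle x\rangle=\partial_\alpha\pi[\alpha]\big|_{\alpha=\xi}.
\end{equation}
On polynomial vectors, \eqref{cross} and \eqref{derivative} hold for arbitrary $x$.

\begin{lemma}\label{padding}
Let $\omega$ be a wedge of blocks whose polynomial $D$ has degree $\chi(\LA)$. Compute $h(\LA)$ and $h(X^d\LA)$ from the same basis in \eqref{split}. Then, in $B[\alpha_1,\dots,\alpha_d]$,
\[
\big(\pi[\alpha_1]\wedge\dots\wedge\pi[\alpha_d]\wedge\omega\big)\big(h(X^d\LA)^\sigma\big)
=\prod_{i<i'}(\alpha_i-\alpha_{i'})^2\prod_iD(\alpha_i)\cdot\omega\big(h(\LA)^\sigma\big).
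\]
\end{lemma}

\begin{proof}
We omit $\sigma$ and put $f=\prod(X-\alpha_i)$. Suppose that $n_1,n_2\ge0$. After a unitriangular change, the basis of $H(X^d\LA)$ consists of the $2d$ vectors $X^ib_1,X^ib_2$ with $i<d$, followed by $f$ times the basis of $H(\LA)$. The $2d$ forms $\ell^\pm[\alpha_i]$ vanish on the second group. Their determinant on the first group is the square of a Vandermonde determinant, since $\det(b_1,b_2)=1$. Now apply \eqref{scale}.

Suppose instead that, say, $n_1<0$. Then the right side is zero. On the left, either $h(X^d\LA)=0$, or the $2d$ forms have rank at most $(n_1+d)+d<2d$ on $H(X^d\LA)$. So the left side is zero too.
\end{proof}

\begin{coro}\label{vanish}
Let $\omega$ be a wedge of blocks whose polynomial $D$ has degree $N-2$. If $X^2-x$ divides $D'$, then $(\mu\langle x\rangle\wedge\omega)(h(\LA_\ee)^\sigma)=0$ for all $\ee$ and $\sigma$.
\end{coro}

\begin{proof}
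Apply Lemma~\ref{padding} with $d=1$ and $\LA=X^{-1}\LA_\ee$. Differentiate in $\alpha_1$, and substitute $\xi\in B[\xi]/(\xi^2-x)$. By \eqref{derivative}, the value is a multiple of $D'(\xi)=0$.
\end{proof}

The next formula is the central step.

\begin{lemma}\label{hecke}
Let $\omega=\bigotimes_\sigma\omega_\sigma\colon\mathcal Y\to B$, where $\omega_\sigma$ is a wedge of blocks with polynomial $D_\sigma$ of degree $N$. Let $P=\sqrt\wp\in\Fq[X]$. Then
\[
\sum_{\delta\in\Gamma\backslash\Delta_\wp}\omega\big(\delta^{-1}\Theta(\delta\ee)\big)
=\prod_\sigma\ \prod_{P^\sigma(\alpha)=0}\frac{D_\sigma'(\alpha)}{D_\sigma(\alpha)}\cdot\omega(\Theta(\ee)).
\]
\end{lemma}

\begin{proof}
The polynomial $P$ is monic and irreducible, of degree $d=\deg\wp$. Write $\LA=\LA_\ee$. Since $P\tilde\delta^{-1}=\delta^{\adj}$, we have
\[
P\tilde\delta^{-1}H(\tilde\delta\LA)=\delta^{\adj}\Fq[X]^2\cap X^d\LA.
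\]
As $\delta$ varies, $\delta^{\adj}A^2$ runs over the kernels of the maps $v\mapsto s_1v_1+s_2v_2\bmod\wp$, with $s\in\PP^1(A/\wp)$. We choose $s_1,s_2\in A$. The displayed space is then the subspace of $H(X^d\LA)$ on which $s_1v_1+s_2v_2\equiv0\bmod P^2$. Let $\eta_s$ be the wedge of the $2d$ coefficients of this remainder. By $(*)$ and \eqref{scale},
\begin{equation}\label{oneterm}
\prod_{\sigma,\alpha}D_\sigma(\alpha)\cdot\omega\big(\delta^{-1}\Theta(\delta\ee)\big)
=\prod_\sigma(\eta_s^\sigma\wedge\omega_\sigma)\big(h(X^d\LA)^\sigma\big).
\end{equation}

In $\eta_s^\sigma$, replace the coefficients of the remainder by its values and first derivatives at the roots $\alpha$ of $P^\sigma$. This multiplies $\eta_s^\sigma$ by the confluent Vandermonde determinant $(\disc P^\sigma)^2$. The product of these factors over $\sigma$ is $1$. Now $s_1,s_2\in\Fq[X^2]$ have derivative zero. By \eqref{cross} and \eqref{derivative}, the root $\alpha$ therefore contributes the $2$-form
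\begin{equation}\label{threeterms}
\tau(s_1)^2\,\ell^+\langle\alpha^2\rangle+\tau(s_1s_2)\,\partial_\alpha\pi[\alpha]+\tau(s_2)^2\,\ell^-\langle\alpha^2\rangle,
\end{equation}
where $\tau(a)=a^\sigma(\alpha)$.

As $(\sigma,\alpha)$ varies, $\tau$ runs over all $de$ embeddings of $A/\wp$ into $\FF$. These are the powers $\tau_0^{2^i}$, $0\le i<de$, of one of them. Expand the product of the forms \eqref{threeterms}. Each term has a coefficient
\[
\tau_0\big(s_1^as_2^{2(q^d-1)-a}\big),\qquad a=\sum_{i<de}a_i2^i,\quad a_i\in\{0,1,2\}.
\]
By \eqref{powersum}, the sum over $s$ keeps only $a=q^d-1$, and this forces every $a_i=1$. So only the product of all the middle terms in \eqref{threeterms} survives.

It follows that the sum of \eqref{oneterm} over $\delta$ is obtained from the left side of Lemma~\ref{padding} as follows: apply $\partial_{\alpha_1}\cdots\partial_{\alpha_d}$, substitute the roots of $P^\sigma$, and multiply over $\sigma$. Squares have derivative zero. So the right side of that lemma gives
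\[
\prod_\sigma\Big(\disc P^\sigma\prod_\alpha D_\sigma'(\alpha)\Big)\cdot\omega(\Theta(\ee))
=\prod_{\sigma,\alpha}D'_\sigma(\alpha)\cdot\omega(\Theta(\ee)).\qedhere
\]
\end{proof}

\subsection{The Equations of a Forest}

Fix a forest $F$ on $\nu$. Let $B_0=\FF_2[\eps_u]/(\eps_u^2)$, with one variable for each bit $u$ of $\nu$. From now on $B=B_0\otimes_{\FF_2}E$, and $\mm$ is its maximal ideal. For each bit $u$ put
\[
x_u=\vt^u(1+\eps_u),\qquad\text{so that } x_u^2=T^u.
\]

\begin{lemma}\label{hensel}
There are elements $x_u=\vt^uz_u$ for $u\in C\cup R$, with $z_u\in B_0[[\vt]]$ and
\[
z_u\equiv\prod_{b\text{ a bit of }u}(1+\eps_b)\pmod\vt,
\]
such that the polynomials $W_\sigma=\prod_{u\in U_\sigma}(X-x_u)$ satisfy
\begin{equation}\label{bethe}
W_\sigma'(X)=\prod_{u\in C_\sigma\cup R_\sigma}(X^2-x_u)\qquad\text{for all }\sigma.
\end{equation}
\end{lemma}

\begin{proof}
Put $z_u=1+\eps_u$ for the bits $u$, and treat the other $z_u$ as unknowns. Let $U_\sigma=\{u_1<\dots<u_{2n+1}\}$. Then $W'_\sigma(X)=G_\sigma(X^2)$, where
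\[
G_\sigma(Y)=\sum_{r=0}^nY^{n-r}\sum_{I\subset U_\sigma,\ |I|=2r}\ \prod_{u\in I}x_u.
\]
By Lemma~\ref{comb}(b), the set $C_\sigma\cup R_\sigma$ consists of the increasing numbers $t_i=u_{2i-1}+u_{2i}$, for $1\le i\le n$. We impose the equations $G_\sigma(x_{t_i})=0$, one for each unknown.

In $G_\sigma(x_{t_i})$, the term indexed by $I$ carries $\vt$ to the power $(n-r)t_i+\sum_{u\in I}u$. This exponent is least exactly when $I$ is the initial segment of length $2i-2$ or $2i$. Divide by that power of $\vt$. Modulo $\vt$, the equation becomes
\[
z_{u_1}\cdots z_{u_{2i-2}}\,z_{t_i}^{\,n-i}\,\big(z_{t_i}-z_{u_{2i-1}}z_{u_{2i}}\big)=0.
\]
The stated residues solve all these equations. If we order the unknowns by the size of their index, the Jacobian at this solution is triangular, with units on the diagonal. Hensel's lemma gives a solution in $B_0[[\vt]]$. The $n$ roots $x_{t_i}$ of the monic polynomial $G_\sigma$ differ by units of $B$, so \eqref{bethe} follows.
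\end{proof}

Let $w_u\in E$ be the residue of $x_u$ modulo $\mm$. Then $w_u\in\vt^u(1+\vt\FF_2[[\vt]])$. In particular, every $x_u$ is generic.

\subsection{The Cocycle of a Forest}

Choose an odd $N$ with $N\ge|U_\sigma|+2|C_\sigma|$ for all $\sigma$. Let $\pi_\sigma=\pi[\vt^{-1}]\wedge\pi[\vt^{-2}]\wedge\cdots$, with $(N-|U_\sigma|-2|C_\sigma|)/2$ factors. These factors serve only to make the degrees equal to $N$. For $v=\bigotimes_u\ell_u\in L_\nu$, define $\omega_v\colon\mathcal Y\to B$ by
\begin{equation}\label{omega}
\omega_v=\sum_{s\in\{\pm\}^C}\ \bigotimes_\sigma\Big(\pi_\sigma\wedge\bigwedge_{u\in Z_\sigma(\nu)}\ell_u[x_u]\wedge\bigwedge_{u\in C_{\sigma-1}}\ell^{s_u}[x_u]\wedge\bigwedge_{u\in C_\sigma}\ell^{-s_u}\langle x_u\rangle\Big).
\end{equation}
Extend this linearly in $v$, and put $c_F(\ee,v)=\omega_v(\Theta(\ee))$.

\begin{lemma}\label{eigen}
We have $c_F\in\cC(L_\nu)\otimes_KB$, and $\bT_\wp c_F=\Phi(\wp)c_F$, where
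\[
\Phi(a)=\prod_\sigma\prod_{u\in R_\sigma}a^{[\sigma]}(x_u).
\]
\end{lemma}

\begin{proof}
For $a\in K^\times$ put $\psi(a)=\prod_\sigma\prod_{u\in Z_\sigma(\nu)}(\sqrt a)^\sigma(x_u)$. We claim that for all $g\in\GL_2(K)$ and all edges $\ee$,
\begin{equation}\label{equivariant}
\omega_{gv}(\Theta(\ee))=\psi(\det g)\,\omega_v(g^{-1}\Theta(\ee)).
\end{equation}
To prove it, we compose each block of $\omega_v$ with $\tilde g^{-1}=g^{\adj}/\sqrt{\det g}$.

The forms $\pi_\sigma$ do not change, because $\det\tilde g=1$. For a bit $u\in Z_\sigma(\nu)$, we have $a^\sigma(x_u)=a^u$ for all $a\in K$. So $\ell_u[x_u]$ becomes $(g\ell_u)[x_u]$ divided by $(\sqrt{\det g})^\sigma(x_u)$. These blocks account for $\psi$.

Now let $u\in C_\sigma$, and adjoin $\xi$ with $\xi^2=x_u$. The matrix $\gamma=g^\sigma(\xi)$ has entries in $B$. Multiplication by an element of $B[\xi]$ has determinant equal to the square of that element. Hence, in the factors indexed by $\sigma$ and by $\sigma+1$ respectively,
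\[
\ell\langle x_u\rangle\mapsto\frac{(\ell\circ\gamma^{\adj})\langle x_u\rangle}{\det\gamma},\qquad
\ell[x_u]\mapsto\frac{(\ell\circ(\gamma^{\adj})^{(2)})[x_u]}{\det\gamma}.
\]
By \eqref{cross}, the pairs $\ell^\pm\langle x_u\rangle$ and $\ell^\pm[x_u]$ transform by the same matrix of determinant $1$, up to multiples of $\mu\langle x_u\rangle$. So the sum over $s_u$ in \eqref{omega} is invariant, up to terms that contain $\mu\langle x_u\rangle$ in the factor indexed by $\sigma$.

Such terms vanish on $\Theta(\ee)$. Indeed, any further factors $\mu$ are sums of blocks by \eqref{cross}. After expanding them, the remaining blocks at $\sigma$ have polynomial $D=W_\sigma\cdot Q(X^2)$ for some $Q$. By \eqref{bethe}, $X^2-x_u$ divides $D'$, and Corollary~\ref{vanish} applies. This proves \eqref{equivariant}.

Lemma~\ref{harmonic} and \eqref{equivariant} show that $c_F\in\cC(L_\nu)\otimes B$. In every term of \eqref{omega}, the polynomial $D_\sigma$ is $W_\sigma$ times a polynomial in $X^2$. So \eqref{equivariant} and Lemma~\ref{hecke} show that $\bT_\wp$ multiplies $c_F$ by
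\[
\psi(\wp)\prod_{\sigma,\alpha}\frac{W'_\sigma(\alpha)}{W_\sigma(\alpha)}
=\psi(\wp)\prod_\sigma\frac{\prod_{u\in C_\sigma\cup R_\sigma}P^{\sigma+1}(x_u)}{\prod_{u\in U_\sigma}P^\sigma(x_u)}
=\prod_\sigma\prod_{u\in R_\sigma}P^{\sigma+1}(x_u).
\]
Here we used \eqref{bethe}, the fact that the $\alpha^2$ are the roots of $P^{\sigma+1}$, and $U_\sigma=Z_\sigma(\nu)\cup C_{\sigma-1}$. Finally, $P^{\sigma+1}(x)=\wp^{[\sigma]}(x)$.
\end{proof}

\begin{lemma}\label{nonzero}
The cocycle $c_F$ is non-zero modulo $\mm$.
\end{lemma}

\begin{proof}
We give a sign $s^0_u=\pm1$ to each $u\in\bigcup U_\sigma$. The elements left at the end of the run get $+$. If $a<b$ have a recorded sum, then $a$ gets $+$ and $b$ gets $-$. Working backwards, if $a+b$ is carried, then $a$ and $b$ both get the sign of $a+b$.

Let $v=\bigotimes_u\ell^{s^0_u}$, over the bits of $\nu$. Write $N=2n+1$, and let $\ee$ be the edge with $\LA_\ee=X^n\cO\oplus X^{n-1}\cO$. Modulo $\mm$, the value $c_F(\ee,v)$ is a sum over the sign choices $s$ that agree with $s^0$ on the bits. We show that the term $s^0$ has strictly smaller valuation than all the others.

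For each $\sigma$, attach the following signed points to $s$:
\begin{itemize}
\item the point $w_u$, with sign $s_u$, for $u\in U_\sigma$;
\item the double point $\sqrt{w_u}$, with sign $-s_u$, for $u\in C_\sigma$;
\item the points $\vt^{-i}$ of $\pi_\sigma$, once with each sign.
\end{itemize}
The space $H(\LA_\ee)$ consists of the pairs of polynomials of degrees at most $n$ and $n-1$. So the term $s$ vanishes unless, for every $\sigma$, there are $n+1$ positive and $n$ negative points, counted with multiplicity. In that case it is a product of confluent Vandermonde determinants. It equals the product, over $\sigma$ and with multiplicities, of the differences of distinct points of equal sign.

The double point of a carried step $a<b$ has valuation $(a+b)/2$. By Lemma~\ref{comb}(b), distinct points at $\sigma$ therefore have distinct valuations. So the valuation of each difference is the smaller of the two valuations. The pairs that involve a point $\vt^{-i}$ contribute an amount independent of $s$. For $t\ge0$, let $p^\pm_\sigma(t)$ count the points of sign $\pm$ with valuation greater than $t$, and put $d_\sigma=p_\sigma^+-p_\sigma^-$. The sum $p_\sigma^++p_\sigma^-$ does not depend on $s$. Hence the term $s$ is non-zero exactly when all $d_\sigma(0)=1$, and then its valuation is
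\[
\text{const}+\sum_\sigma\int_0^\infty\left[\binom{p_\sigma^+}2+\binom{p_\sigma^-}2\right]dt
=\text{const}'+\frac14\sum_\sigma\int_0^\infty d_\sigma(t)^2\,dt,
\]
with constants independent of $s$.

The elements of $U_\sigma$ cut the half-line $t>0$ into intervals. On the unbounded one, $d_\sigma=0$. The others are of three kinds.
\begin{enumerate}
\item[(1)] On an interval that does not belong to a step, $d_\sigma$ is odd, so $d_\sigma^2\ge1$.
\item[(2)] On the interval $(a,b)$ of a recorded step, $d_\sigma^2\ge0$.
\item[(3)] On the interval $(a,b)$ of a carried step, $d_\sigma$ is even and jumps by $2$ at the midpoint. So $\int_a^bd_\sigma^2\ge2(b-a)$.
\end{enumerate}
For $s=s^0$, the signs of the points of each step add up to zero. So $d_\sigma=1$ in case (1), and $d_\sigma=0$ in case (2). In case (3), $d_\sigma$ takes the values $0$ and $2$. Thus the term $s^0$ is non-zero and attains every lower bound.

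Suppose that $s$ also attains every lower bound. Take a carried step with $s_a=s_b$. The values of $d_\sigma$ just below $a$ and just above $b$ differ by $2s_a-2s_{a+b}$. Both values are $\pm1$, so $s_{a+b}=s_a$. By induction along the run, $s=s^0$.
\end{proof}

\begin{lemma}\label{algebra}
The $E$-subalgebra $B_F\subset B$ generated by the $\Phi(\wp)$ is isomorphic to $E[\eps_1,\dots,\eps_m]/(\eps_1^2,\dots,\eps_m^2)$, where $m=m(F)$.
\end{lemma}

\begin{proof}
For $u\in R$ put $y_u=x_u-w_u\in\mm$. Modulo $\vt$, the linear part of $\vt^{-u}y_u$ is the sum of the $\eps_b$ over the bits $b$ of $u$. By Lemma~\ref{comb}(a), the $y_u$ are linearly independent in $\mm/\mm^2$. Every element of $\mm$ has square zero, so an automorphism of $B$ takes $m$ of the variables to the $y_u$. Hence $B'=E[y_u:u\in R]$ has the stated form, and it contains $B_F$.

The function $\Phi$ is multiplicative, so $B_F$ contains $\Phi(1+T^n)=\prod_{u\in R}(1+x_u^n)$. For odd $n$, the linear part of this element in the $y_u$ is a non-zero multiple of
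\[
\sum_{u\in R}\frac{w_u^{n-1}}{1+w_u^n}\,y_u.
\]
Suppose that a linear form $y_u\mapsto a_u$ kills these sums for all odd $n$. The coefficient of $y_u$ has valuation $(n-1)u$. So for large $n$ the terms with $a_u\ne0$ have distinct valuations, and therefore all $a_u$ vanish. Thus $B_F$ surjects onto the cotangent space of $B'$, and $B_F=B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $j\in J_k$, $\nu=k-2-2j$, and $M=\cC(\det^j\otimes L_\nu)\otimes_KE$. For a forest $F$ on $\nu$, Lemma~\ref{eigen} gives $c_F\in M\otimes_EB$, on which $\TT_\wp=\wp\bT_\wp$ acts by $\wp^{j+1}\Phi(\wp)$. Put
\[
M_F=\{(1\otimes\rho)c_F:\ \rho\in\Hom_E(B,E)\}\subset M.
\]
This is a Hecke submodule. A polynomial in the Hecke operators acts on $c_F$ by some $b\in B_F$, and it kills $M_F$ exactly when $bc_F=0$. By Lemma~\ref{nonzero}, $c_F$ takes a unit value, so this happens only for $b=0$. Thus the Hecke algebra acts on $M_F$ through $B_F$, and $B_F$ acts faithfully.

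Choose $f_F\in M_F$ that is not killed by $\prod_{u\in R}y_u$. Every non-zero ideal of $B_F$ contains this product. So $B_Ff_F$ is free of rank one over $B_F$, and has dimension $2^{m(F)}$. Its only eigensystem is \eqref{eigsys}.

By Lemmas~\ref{separate} and~\ref{comb}(c), distinct forests of weight $k$ give distinct eigensystems. So the sum of the modules $B_Ff_F$ in $M$ is direct, and by Lemma~\ref{dimension} it is all of $M$. Different values of $j$ also have no eigensystem in common. Hence the filtration in Lemma~\ref{dimension} splits over $E$ according to generalized eigenspaces, and
\[
\cC(\Sym^{k-2})\otimes_KE\cong\bigoplus_FB_F
\]
as Hecke modules, with Hecke algebra $\prod_FB_F$.

The space $\cC(\Sym^{k-2})$ and its Hecke operators are defined over $K$. Isomorphism of finite-dimensional algebras, and freeness of finite-dimensional modules, are unaffected by an extension of algebraically closed fields. So the result passes from $\overline E$ to the algebraic closure of $K$, and from there to $\CC$. Theorem~\ref{residue} and Lemma~\ref{algebra} complete the proof.
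\end{proof}

\end{document}
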